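\documentclass[12pt, reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\lcm}{lcm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{An Improved Exponent for Small Fractional Parts of Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every real polynomial $P$ of degree $k$ with $P(0)=0$ satisfies $\min_{1\le n\le N}\|P(n)\|\ll_k N^{-(4-o(1))/k^2}$, which quadruples the best known exponent as $k\to\infty$.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}

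Following work of Heilbronn \cite{heilbronn} and Danicic \cite{danicic} on monomials, Davenport \cite{davenport} showed that every real polynomial $P(x)=\alpha_kx^k+\dots+\alpha_1x$ satisfies
\begin{equation}\label{main}
\min_{1\le n\le N}\|P(n)\|\ll_{k,\eps}N^{-\mu+\eps}
\end{equation}
with $\mu=1/(2^k-1)$, where $\|\cdot\|$ is the distance to the nearest integer. Baker obtained $\mu=2^{1-k}$ in \cite{baker82}. After the proof of the main conjecture in Vinogradov's mean value theorem \cite{bdg}, he obtained $\mu=1/(2k(k-1))$ for $k\ge 8$ in \cite{baker16}. Hu \cite{hu} recently raised this to $1/(k(k-1))$, which is the exponent that the mean value theorem gives in Weyl's inequality. We show that \eqref{main} holds well beyond that exponent.

\begin{theorem}\label{main_thm}
For every $k\ge1$, the bound \eqref{main} holds for all real $\alpha_1,\dots,\alpha_k$ with
\begin{equation}\label{smallk}
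\mu=\frac{2}{k(k+1)}.
\end{equation}
It also holds with an explicit exponent $\mu=\mu_k$ satisfying
\begin{equation}\label{largek}
\mu_k=\frac{4+O(k^{-2/3})}{k^2}.
\end{equation}
\end{theorem}

This improves on the results above for every $k\ge5$. The table shows admissible values of $1/\mu$, rounded up, from \eqref{smallk} and Theorem \ref{general} below.
\[
\begin{array}{l|ccccccc}
k&5&6&7&10&20&50&100\\ \hline
\text{previous}&16&30&42&90&380&2450&9900\\
\text{new}&15&21&28&51&156&787&2876
\end{array}
\]
One expects \eqref{main} to hold with $\mu=1$, and this remains open. We can say a little more for monomials, and we can also treat inhomogeneous approximation.

\begin{theorem}\label{inhom}
Let $k\ge4$, and let
\[
\rho_k=\frac{4k-2}{(k+1)^2(k+2)}.
\]
If $P(x)=\alpha_kx^k$, then \eqref{main} holds with $\mu=\rho_k$. If $P$ is arbitrary and there are coprime integers $a,q$ with $|\alpha_k-a/q|\le q^{-2}$ and $N^2\le q\le N^{k-2}$, then
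\begin{equation}\label{inhomeq}
\sup_{\gamma\in\R}\ \min_{1\le n\le N}\|P(n)-\gamma\|\ll_{k,\eps}N^{-\rho_k+\eps}.
\end{equation}
\end{theorem}

For example, $\rho_5=1/14$, $\rho_6>1/18$ and $\rho_{20}>1/125$. The corresponding exponents for monomials in \cite{danicic}, \cite{baker16} and \cite{vw} are $1/16$, $1/30$ and $1/222.16$. For monomials of large degree, smooth Weyl sums give much better exponents than ours (see Wooley \cite{wooley} and the recent work of Davidson \cite[Section 11]{davidson}).

The usual approach to \eqref{main} starts from the fact that if $\|P(n)\|\ge\delta$ for all $n\le N$, then some multiple of $P$ has a Weyl sum of size $\gg\delta N$. The mean value theorem allows about $\delta^{-k^2}$ essentially different polynomials with a sum this large, and one compares that number with the number of translates of $P$. We gain one factor of $2$ by treating all the multiples of $P$ together: only about $\delta^{-k^2/2}$ essentially different polynomials can miss an interval of length $\delta$. We gain the other by using the nearly $N^2$ polynomials $h\mapsto P(n+dh)$ in place of the translates.

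The first step adapts the refined decoupling argument of Guth, Iosevich, Ou and Wang \cite{giow}. A weighted form of refined decoupling for the moment curve is given by Carbery, Li, Pang and Yung \cite{clpy}, and decoupling for the associated cones is applied to incidence problems by Gan, Guo and Wang \cite{ggw}. In the second step, the use of translates is due to Vinogradov \cite{vinogradov}, and the progressions $n+dh$ are familiar from his work and from that of Burgess \cite{burgess}.

\section{Notation and Preliminaries}

\subsection{Decoupling for the moment curve}
Write
\[
T_k=\frac{k(k+1)}{2}\quad(k\ge0),\qquad \Gamma(t)=(t,t^2,\dots,t^k).
\]
The only deep result that we need is the following theorem of Bourgain, Demeter and Guth \cite{bdg}. The form stated here is contained in \cite[Theorem 1.2 and Lemma 3.6]{glyz}.

\begin{lemma}\label{decoupling}
Let $k\ge1$, let $C,\eta>0$, and let $K\ge 2$ be a power of $2$. For $0\le i<K$, let $f_i$ be a Schwartz function on $\R^k$ whose Fourier transform is supported within distance $CK^{-k}$ of $\Gamma([i/K,(i+1)/K])$. Then
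\[
\int_{\R^k}\Big|\sum_if_i\Big|^{2T_k}\ll_{k,C,\eta}K^{\eta}\Big(\sum_i\|f_i\|_{L^{2T_k}}^2\Big)^{T_k}.
\]
\end{lemma}

\subsection{Estimates for kernels}
Let $\T=\R/\Z$ and $e(y)=e^{2\pi iy}$. For $M>0$ and $y\in\T$, define
\[
w_M(y)=\frac{M}{(1+M\|y\|)^2}.
\]
For $A\ge1$ and $z\in\R$, the definition gives
\begin{equation}\label{wprops}
A^{-1}w_M(y)\le w_{AM}(y)\le Aw_M(y),\qquad w_M(y+z)\le(1+M|z|)^2w_M(y).
\end{equation}
For $M\ge1$, the Poisson kernel $\mc P_M(y)=\sum_{n\in\Z}e^{-|n|/M}e(ny)$ equals $(1-\varrho^2)/|1-\varrho e(y)|^2$ with $\varrho=e^{-1/M}$. Hence there are absolute constants $c_1,c_2>0$ with
\begin{equation}\label{poisson}
c_1w_M(y)\le\mc P_M(y)\le c_2w_M(y).
\end{equation}
A \emph{bump of size $B$} is a smooth function $\chi$ supported in $[1/2,2]$ such that $|\chi|,|\chi'|,|\chi''|\le B$. Its Fourier transform is $O(B(1+|\xi|)^{-2})$, so Poisson summation yields
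\begin{equation}\label{bump}
\sum_{n\ge1}\chi(n/M)e(ny)\ll Bw_M(y)\qquad(M\ge1).
\end{equation}

\subsection{Notation}
The letter $p$ denotes a prime, and $\meas$ is the Haar probability measure on $\T^{k+1}$. A \emph{dyadic} number is an element of $\{1,2,4,\dots\}$. Implied constants may depend on $k$ and on the fixed parameters $\eps,\eta,\sigma$. They never depend on the coefficients of a polynomial or on the numbers $\gamma$ and $\theta_h$.

\section{General Results}

We will derive \eqref{largek} from the next theorem, which also covers polynomials with a gap in their coefficients.

\begin{theorem}\label{general}
Let $0\le l<m\le k$ be integers with $m\ge3$, and define
\begin{equation}\label{sdef}
s=\max\Big\{\frac{T_{k+1}}2+T_l,\ \frac{m+1}{2m-1}\,(T_{k+1}+T_l)\Big\}.
\end{equation}
If $\alpha_j=0$ for $l<j<m$, then \eqref{main} holds with $\mu=1/s$.
\end{theorem}

The main ingredient is a bound for the probability that a random polynomial misses a sequence of targets. Given an integer $H\ge1$ and real numbers $\theta_1,\dots,\theta_H$, we write
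\begin{equation}\label{yh}
y_h(\mathbf x)=x_0+x_1h+\dots+x_kh^k-\theta_h\qquad(\mathbf x\in\T^{k+1}),
\end{equation}
and
\[
\mc E(\delta)=\{\mathbf x\in\T^{k+1}:\|y_h(\mathbf x)\|\ge\delta\text{ for }1\le h\le H\}.
\]

\begin{theorem}\label{measure}
Let $k\ge1$ and $0<\delta\le1/2$. Then $\meas\mc E(\delta)\ll_{k,\eps}H^\eps(\delta H)^{-T_k}$.
\end{theorem}

Theorem \ref{measure} is proved in Sections \ref{sec:mean} and \ref{sec:detect}. We record two consequences now.

\begin{corollary}\label{boxes}
The set $\mc E(\delta)$ is covered by $O(H^\eps\delta^{-T_{k+1}})$ disjoint boxes such that any two points $\mathbf x,\mathbf x'$ of the same box satisfy
\begin{equation}\label{samebox}
\|x_j-x_j'\|\le\frac{\delta H^{-j}}{2k+2}\qquad(0\le j\le k).
\end{equation}
\end{corollary}

\begin{proof}
Partition $\T^{k+1}$ into boxes whose $j$th side has length $\lceil(2k+2)H^j/\delta\rceil^{-1}$. Each box has measure $\gg\delta^{k+1}H^{-T_k}$. By \eqref{samebox}, a box that meets $\mc E(\delta)$ is contained in $\mc E(\delta/2)$. The result follows from Theorem \ref{measure}, since $T_k+k+1=T_{k+1}$.
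\end{proof}

\begin{corollary}\label{translates}
For every $k\ge1$, the bound \eqref{main} holds with $\mu=1/T_k$.
\end{corollary}

\begin{proof}
The case $k=1$ is Dirichlet's theorem. Let $k\ge2$ and $N\ge2$, and let $\delta$ be the minimum in \eqref{main}, which we may assume is positive. Put $H=\lfloor N/2\rfloor$. For $1\le n\le H$, write
\[
P(n+h)=\alpha_kh^k+\sum_{j=0}^{k-1}x_j(n)h^j.
\]
We apply Corollary \ref{boxes} in degree $k-1$, with $\theta_h=-\alpha_kh^k$. Every point $\mathbf x(n)$ lies in $\mc E(\delta)$. If $\mathbf x(n)$ and $\mathbf x(n')$ lay in the same box for some $n>n'$, then \eqref{samebox} would give
\[
\|P(n+h)-P(n'+h)\|\le\delta/2\qquad(h\in\Z,\ |h|\le H).
\]
Taking $h=-n'$ and using $P(0)=0$, we would have $\|P(n-n')\|\le\delta/2$, which is false. So the $H$ points lie in different boxes, and $H\ll H^\eps\delta^{-T_k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_thm}, assuming Theorems \ref{general} and \ref{measure}]
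Corollary \ref{translates} gives \eqref{smallk}. For $k\ge3$, we apply Theorem \ref{general} with $l=\lfloor k^{2/3}\rfloor$ and $m=l+1$, in which case there is no condition on $P$. We have $T_l\ll k^{4/3}$ and $(m+1)/(2m-1)=1/2+O(k^{-2/3})$. Therefore $s=k^2/4+O(k^{4/3})$, and \eqref{largek} follows.
\end{proof}

The last four entries of the table in the introduction come from the choices $l=4,6,12,19$, with $m=l+1$.

\section{A Weighted Mean Value Estimate}\label{sec:mean}

In this section and the next, we write $T=T_k$ and keep the notation \eqref{yh}. Define
\[
W_M(\mathbf x)=\sum_{h=1}^Hw_M(y_h(\mathbf x)).
\]
Thus $W_M/M$ is a smoothed count of those $h$ for which $y_h$ is within $1/M$ of an integer. For bounded $M$, the following lemma is a form of Vinogradov's mean value theorem. What matters for us is its dependence on $M$.

\begin{lemma}\label{weighted}
Let $M\ge1$, let $\chi$ be a bump of size $B$, and let $\phi(y)=\sum_{n}\chi(n/M)e(ny)$. Then
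\[
\int_{\T^{k+1}}\Big|\sum_{h=1}^H\phi(y_h(\mathbf x))\Big|^{2T}\frac{d\mathbf x}{W_M(\mathbf x)^{T-1}}\ll_{k,\eps}B^{2T}H^{1+\eps}M^{T}.
\]
\end{lemma}

\begin{proof}
Let $K$ be a large power of $2$, to be chosen in terms of $k$ and $\eps$. As in the treatment of cones by Pramanik and Seeger \cite{ps}, we first restrict $n$ to a narrow range. A smooth partition of unity splits $\chi$ into $O_K(1)$ bumps of size $O_K(B)$ with short supports. By Minkowski's inequality, we may therefore assume that for some $M_0\in[M/2,2M]$,
\begin{equation}\label{narrow}
|n/M_0-1|\le K^{-k}\quad\text{whenever }\chi(n/M)\ne0.
\end{equation}
Let $w=w_{M_0K^{-k}}$, so that $w\asymp_Kw_M$ by \eqref{wprops}. For an interval $I$, define
\[
F_I=\sum_{h\in I}\phi(y_h),\qquad V_I=\sum_{h\in I}w(y_h),\qquad \mc I(I)=\int_{\T^{k+1}}|F_I|^{2T}V_I^{1-T}\,d\mathbf x.
\]
Here $h$ is restricted to $\{1,\dots,H\}$, and intervals that contain no such $h$ are omitted throughout. We claim that if $I=[a,a+L)$ is divided into $K$ equal half-open intervals $J$, then
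\begin{equation}\label{onestep}
\mc I(I)\le C(k,\eps)K^{\eps/2}\sum_J\mc I(J),
\end{equation}
where $C(k,\eps)$ does not depend on $K$. The implied constants in the proof of \eqref{onestep} are also independent of $K$.

For $\mathbf z\in\R^k$, let $\mathbf v(\mathbf z)\in\R^{k+1}$ be the coefficient vector of the polynomial
\[
h\longmapsto M_0^{-1}\,\mathbf z\cdot\Gamma\Big(\frac{h-a}{L}\Big).
\]
On $I$, this polynomial has absolute value at most $\sqrt k\,|\mathbf z|/M_0$. It follows from \eqref{wprops} that
\begin{equation}\label{slow}
\omega(\mathbf z)^{-1}\le\frac{V_J(\mathbf x+\mathbf v(\mathbf z))}{V_J(\mathbf x)}\le\omega(\mathbf z),\qquad\omega(\mathbf z)=(1+\sqrt k\,K^{-k}|\mathbf z|)^2,
\end{equation}
and the same holds with $I$ in place of $J$.

Fix a Schwartz function $\psi$ on $\R^k$ such that $|\psi|\ge1$ on the unit ball and $\widehat\psi$ is supported in the unit ball. For fixed $\mathbf x$, put
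\[
f_J(\mathbf z)=\psi(K^{-k}\mathbf z)F_J(\mathbf x+\mathbf v(\mathbf z)).
\]
The second factor is a linear combination of exponentials with frequencies $(n/M_0)\Gamma((h-a)/L)$, where $h\in J$. By \eqref{narrow}, the functions $f_J$ satisfy the hypothesis of Lemma \ref{decoupling} with $C=1+\sqrt k$. Since $V_I=\sum_JV_J$, that lemma and H\"older's inequality give
\begin{align*}
\int_{|\mathbf z|\le K^k}|F_I(\mathbf x+\mathbf v(\mathbf z))|^{2T}d\mathbf z
&\ll K^{\eps/2}\Big(\sum_J\|f_J\|_{L^{2T}}^2\Big)^T\\
&\le K^{\eps/2}\,V_I(\mathbf x)^{T-1}\sum_JV_J(\mathbf x)^{1-T}\int_{\R^k}|f_J(\mathbf z)|^{2T}d\mathbf z.
\end{align*}
We divide by $V_I(\mathbf x)^{T-1}$ and use \eqref{slow} to move every weight from $\mathbf x$ to $\mathbf x+\mathbf v(\mathbf z)$. We then integrate over $\mathbf x$. Translation by $\mathbf v(\mathbf z)$ preserves Haar measure, so
\[
K^{k^2}\mc I(I)\ll K^{\eps/2}\Big(\int_{\R^k}|\psi(K^{-k}\mathbf z)|^{2T}\omega(\mathbf z)^{T-1}d\mathbf z\Big)\sum_J\mc I(J).
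\]
The integral in parentheses is $O(K^{k^2})$, which proves \eqref{onestep}.

Now fix $K$ so large that $C(k,\eps)\le K^{\eps/2}$, and let $\nu\ge0$ be minimal with $K^\nu\ge H$. Starting from $I=[1,1+K^\nu)$, we apply \eqref{onestep} $\nu$ times and arrive at intervals of length $1$. Each $y_h(\mathbf x)$ is uniformly distributed on $\T$, so by \eqref{bump},
\[
\mc I(I)\le(KH)^{\eps}H\int_\T|\phi|^{2T}w^{1-T}dy\ll B^{2T}H^{1+\eps}\int_\T w_M^{T+1}dy\ll B^{2T}H^{1+\eps}M^T.
\]
As $V_I\asymp W_M$, the lemma follows.
\end{proof}

\section{Detecting polynomials that miss an interval}\label{sec:detect}

We next show that at every point of $\mc E(\delta)$, one of the sums in Lemma \ref{weighted} is comparable to its weight, and that this weight is not too small.

Fix $0<\eta<1/2$ and a dyadic number $A$ with $c_2A^{-\eta}\le c_1/2$. Fix also a smooth function $\chi_0$, supported in $[1/2,2]$, such that $\sum_{L\text{ dyadic}}\chi_0(u/L)=1$ for $u\ge1$. For dyadic $L$ and $M$, define
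\[
F_{L,M}(\mathbf x)=\sum_{h=1}^H\sum_{n\ge1}\chi_0(n/L)\big(e^{-n/M}-e^{-n/(AM)}\big)e(ny_h(\mathbf x)).
\]
With $\lambda=L/M$, the coefficient here is the value at $u=n/L$ of $\chi_0(u)(e^{-\lambda u}-e^{-\lambda u/A})$, which is a bump of size $O(\min\{\lambda,\lambda^{-1}\})$.

\begin{lemma}\label{detector}
For every $\mathbf x\in\mc E(\delta)$, there are dyadic numbers $M\le32/\delta$ and $L\asymp M$ such that
\[
|F_{L,M}(\mathbf x)|\gg W_L(\mathbf x)\gg M^{-\eta}H.
\]
\end{lemma}

\begin{proof}
We suppress $\mathbf x$. Let $M_1$ be the least dyadic number with $M_1\ge1/\delta$. If $M\ge M_1$, then $M\|y_h\|\ge1$ for all $h$, and so
\[
\frac1{4M}\sum_h\|y_h\|^{-2}\le W_M\le\frac1M\sum_h\|y_h\|^{-2}.
\]
Hence $M^\eta W_M<M_1^\eta W_{M_1}$ when $M>16M_1$. The maximum of $M^\eta W_M$ over all dyadic numbers is therefore attained at some $M\le32/\delta$. For this $M$, we have
\begin{equation}\label{maximal}
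W_L\le(M/L)^\eta W_M\quad\text{for all dyadic }L.
\end{equation}
Taking $L=1$ shows that $W_M\gg M^{-\eta}H$. Taking $L=AM$ and using \eqref{poisson}, we find that
\begin{equation}\label{drop}
2\operatorname{Re}\sum_{L\text{ dyadic}}F_{L,M}=\sum_h\big(\mc P_M(y_h)-\mc P_{AM}(y_h)\big)\ge c_1W_M-c_2W_{AM}\ge\frac{c_1}2W_M.
\end{equation}
On the other hand, \eqref{bump} and \eqref{maximal} give
\[
|F_{L,M}|\ll\min\{L/M,M/L\}\,W_L\le\min\{L/M,M/L\}^{1/2}\,W_M.
\]
Thus, if $C$ is large enough in terms of $\eta$, the terms with $L\notin[M/C,CM]$ contribute at most $c_1W_M/4$ to the left side of \eqref{drop}. One of the $O(1)$ remaining values of $L$ has $|F_{L,M}|\gg W_M$, and for this value $W_L\asymp W_M$ by \eqref{wprops}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measure}]
We may assume that $\delta H\ge1$. Fix $L$ and $M$ as in Lemma \ref{detector}. Wherever the conclusion of that lemma holds, we have
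\[
|F_{L,M}|^{2T}W_L^{1-T}\gg W_L^{T+1}\gg(M^{-\eta}H)^{T+1}.
\]
By Lemma \ref{weighted}, the set of such points has measure
\[
\ll H^{1+\eta}M^T(M^{-\eta}H)^{-T-1}\ll H^{(T+2)\eta}(M/H)^T.
\]
We sum over dyadic $M\le32/\delta$ and $L\asymp M$, and take $\eta$ small in terms of $k$ and $\eps$.
\end{proof}

\section{Coincidences between Progressions}\label{sec:coinc}

Fix integers $3\le m\le k$ and real numbers $\sigma,\eta$ with
\begin{equation}\label{sigmacond}
0<\eta<\frac\sigma2,\qquad \sigma T_{k+1}+6\eta<\frac{2m-1}{m+1}.
\end{equation}
Let $N$ be large in terms of these parameters, and set
\[
\delta=N^{-\sigma},\qquad H=\lceil N^{3/(m+1)}\rceil,\qquad D=\frac N{2H},\qquad Z=N^{\sigma T_{k+1}+\eta}.
\]
These choices ensure that
\begin{equation}\label{sizes}
D\ge N^{1/5},\qquad ND\asymp N^{\frac{2m-1}{m+1}},\qquad N^2D\le H^m,\qquad Z\le N^{1-4\eta}D.
\end{equation}
Throughout this section, we assume that for some real $\gamma$,
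\begin{equation}\label{avoid}
\|P(n)-\gamma\|\ge\delta\qquad(1\le n\le N).
\end{equation}
We will deduce that $\alpha_m,\dots,\alpha_k$ are close to rationals with a small common denominator.

Let $n,n'$ range over the integers in $[1,N/2]$, and let $d,d'$ range over the integers in $(D/2,D]$. For a polynomial $G$ of degree at most $k$, define $E_i(G)=E_i(G;n,n',d,d')$ by
\[
G(n+dh)-G(n'+d'h)=\sum_{i=0}^kE_i(G)h^i.
\]
Let $\mc A(d,d')$ be the set of pairs $(n,n')$ such that
\begin{equation}\label{coincidence}
\|E_i(P)\|\le\delta H^{-i}\qquad(0\le i\le k).
\end{equation}
By \eqref{avoid}, the coefficient vector of each polynomial $h\mapsto P(n+dh)$ lies in $\mc E(\delta)$, with $\theta_h=\gamma$. Corollary \ref{boxes} places these vectors in at most $Z$ boxes. By the Cauchy--Schwarz inequality, every set $\mc D$ of integers in $(D/2,D]$ therefore satisfies
\begin{equation}\label{lower}
\sum_{d,d'\in\mc D}|\mc A(d,d')|\gg\frac{N^2|\mc D|^2}{Z}.
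\end{equation}
To obtain upper bounds, we introduce
\[
\mc B(d,d')=\{bd'-b'd:(b,b')\in\mc A(d,d')-\mc A(d,d')\}.
\]
Each $\Delta\in\mc B(d,d')$ is a multiple of $g=\gcd(d,d')$ with $|\Delta|\le ND$. The value of $\Delta$ determines $b$ modulo $d/g$, and then $b$ determines $b'$. Consequently,
\begin{equation}\label{AB}
|\mc A(d,d')|\ll\gcd(d,d')\,H\,|\mc B(d,d')|.
\end{equation}

The approximations that we seek have the form
\begin{equation}\label{major}
\alpha_i=\frac{a_i}{q_i}+\beta_i,\qquad\gcd(a_i,q_i)=1,\qquad1\le q_i\le k!\,ND,\qquad q_i|\beta_i|\ll\delta DN^{1-i}.
\end{equation}
The next lemma lets us pass from each coefficient to the one below it. Put $\kappa_i=k!/(i-1)!$ for $1\le i\le k+1$.

\begin{lemma}\label{transfer}
Let $m-1\le j\le k$, and assume that \eqref{major} holds for $j<i\le k$. Write $P=P_0+P_1$, where $P_0(x)=\sum_{i>j}(a_i/q_i)x^i$. Suppose that $dd'$ is coprime to $q_{j+1}\cdots q_k$ and that $\mc B(d,d')$ contains an integer $\Delta\ne0$. Then the following hold.
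\begin{enumerate}[label=\textup{(\roman*)}]
\item For $j<i\le k$, we have $q_i\mid\kappa_i\Delta$ and $|\Delta\beta_i|\ll\delta DN^{1-i}$.
\item For $j<i\le k$ and $(n,n')\in\mc A(d,d')$, we have $E_i(P_0)\in\Z$ and $|E_i(P_1)|\le\delta H^{-i}$.
\item If $j\ge m$, then $\|\kappa_j\Delta\alpha_jd^{j-1}\|\ll\delta DH^{1-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use downward induction on $j$. Parts (i) and (ii) are empty when $j=k$.

(i) By induction, we need only treat $i=j+1$. Put $v=\kappa_i\Delta$. Part (iii) for $j+1$ provides an integer $z$ with $v\alpha_id^{i-1}=z+O(\delta DH^{1-i})$. By \eqref{major} and \eqref{sizes},
\[
|va_id^{i-1}-zq_i|\ll q_i\delta DH^{1-i}+|v|D^{i-1}q_i|\beta_i|\ll\delta N^2DH^{-i}\le\delta.
\]
The left side is an integer, so it vanishes. As $q_i$ is coprime to $a_id$, we get $q_i\mid v$. We also get $|v\beta_i|d^{i-1}\ll\delta DH^{1-i}$, which is the required bound for $\Delta\beta_i$.

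(ii) Let $q=\lcm(q_{j+1},\dots,q_k)$, with $q=1$ if $j=k$. By (i), we have $q\mid\kappa_{j+1}\Delta$. Hence $q\ll ND$, and $|\beta_r|\ll\delta DN^{1-r}/q$ for $r>j$. For $i>j$, we obtain from \eqref{sizes} that
\[
|E_i(P_1)|\ll\sum_{r\ge i}|\beta_r|N^{r-i}D^i\ll\frac{\delta NDH^{-i}}q\le\frac{\delta}{qN},\qquad\|E_i(P)\|\le\delta H^{-i}\ll\frac\delta{qN}.
\]
Thus $\|E_i(P_0)\|<1/q$. Since $qE_i(P_0)$ is an integer, so is $E_i(P_0)$. It follows that $|E_i(P_1)|=\|E_i(P)\|\le\delta H^{-i}$.

(iii) Choose $(n,n')$ and $(n+b,n'+b')$ in $\mc A(d,d')$ with $\Delta=bd'-b'd$. Let $E_i$ and $\widetilde E_i$ refer to these two pairs, respectively. Put
\[
t=b'/d',\qquad u=n+b,\qquad u'=n+dt=u-\Delta/d',
\]
so that $t\ll H$ and $u,u'\ll N$. For any $G(x)=\sum_{i\le k}g_ix^i$, we have the identity
\[
\sum_i\widetilde E_i(G)h^i-\sum_iE_i(G)(h+t)^i=G(u+dh)-G(u'+dh).
\]
We compare the coefficients of $h^{j-1}$ and multiply by $d'$. This shows that
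\begin{equation}\label{Lambda1}
\Lambda(G):=d'\big(\widetilde E_{j-1}(G)-E_{j-1}(G)\big)-jb'E_j(G)
\end{equation}
is also given by
\begin{equation}\label{Lambda2}
\Lambda(G)=j\Delta g_jd^{j-1}+\sum_{i>j}\binom i{j-1}\Big(d't^{i-j+1}E_i(G)+\Delta g_id^{j-1}\sum_{r=0}^{i-j}u^r(u')^{i-j-r}\Big).
\end{equation}

We apply these formulae to $P_0$, $P_1$ and $P$. By \eqref{Lambda1}, the denominator of $\Lambda(P_0)$ divides $q$. By \eqref{Lambda2}, (i) and (ii), we have $\kappa_{j+1}\Lambda(P_0)\in\Z[1/d']$. Since $\gcd(d',q)=1$, the number $\kappa_{j+1}\Lambda(P_0)$ is an integer. Next, \eqref{Lambda2}, (i) and (ii) give
\[
\Lambda(P_1)=j\Delta\alpha_jd^{j-1}+O(\delta DH^{1-j}).
\]
Finally, \eqref{Lambda1} and \eqref{coincidence} give
\[
\|\Lambda(P)\|\ll\delta DH^{1-j}+\delta NH^{-j}\ll\delta DH^{1-j}.
\]
Since $\Lambda(P)=\Lambda(P_0)+\Lambda(P_1)$ and $\kappa_j=j\kappa_{j+1}$, part (iii) follows.
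\end{proof}

\begin{lemma}\label{allmajor}
The approximation \eqref{major} holds for every $i$ with $m\le i\le k$.
\end{lemma}

\begin{proof}
Let $m\le j\le k$, and assume \eqref{major} for all $i>j$. Put $R=k!\,ND$ and $\xi=C\delta DH^{1-j}$, where $C$ is the implied constant in Lemma \ref{transfer}(iii). By \eqref{sizes}, we have $R\xi\ll\delta$, so $R\xi\le N^{-\eta}$. If $\|r\alpha_j\|\le\xi(D/2)^{1-j}$ for some $1\le r\le R$, then \eqref{major} holds for $i=j$.

Suppose that there is no such $r$. We apply Lemma \ref{descent} with exponent $j-1$ and $q=q_{j+1}\cdots q_k$. It provides a set $\mc D$ of at least $DN^{-\eta}$ integers $d\in(D/2,D]$, coprime to $q$, such that $\|r\alpha_jd^{j-1}\|>\xi$ for $1\le r\le R$. By Lemma \ref{transfer}(iii), we have $\mc B(d,d')\subseteq\{0\}$ for all $d,d'\in\mc D$. Now \eqref{lower} and \eqref{AB} yield
\[
\frac{N^{2-2\eta}D^2}{Z}\ll H\sum_{d,d'\le D}\gcd(d,d')\ll ND\log N.
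\]
This contradicts the last inequality of \eqref{sizes}.
\end{proof}

A second use of \eqref{lower} bounds the common denominator. Define
\begin{equation}\label{QV}
Q=\lcm(q_m,\dots,q_k),\qquad Q_0=\prod_{p\mid Q}p,\qquad V=\max\Big\{1,\ \max_{m\le i\le k}\frac{|\beta_i|N^i}{\delta}\Big\}.
\end{equation}

\begin{lemma}\label{level}
We have $QV\min\{Q_0,D\}\ll ZN^{2\eta}$.
\end{lemma}

\begin{proof}
Let $\mc D$ be the set of primes in $(D/2,D]$ that do not divide $Q$. Since $Q\le N^{2k}$, we have $|\mc D|\gg D/\log N$. Call a pair $(d,d')\in\mc D^2$ \emph{special} if $\mc B(d,d')$ has a nonzero element. To a special pair we may apply Lemma \ref{transfer} with $j=m-1$.

By part (i) of that lemma, every $\Delta\in\mc B(d,d')$ satisfies $Q\mid k!\,\Delta$ and $|\Delta|\ll ND/V$. It is also divisible by $g=\gcd(d,d')$, which is coprime to $Q$. Hence $|\mc B(d,d')|\ll1+ND/(gQV)$, and \eqref{AB} gives
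\begin{equation}\label{special}
|\mc A(d,d')|\ll gH+\frac{N^2}{QV}.
\end{equation}
For pairs that are not special, \eqref{special} holds without the last term.

To count the special pairs, let $p\mid Q$, and let $i$ be the largest index with $p\mid q_i$. Then $E_i(P_0)$ differs from $(a_i/q_i)(d^i-(d')^i)$ by a rational number whose denominator is prime to $p$. Part (ii) of Lemma \ref{transfer} thus forces $d^i\equiv(d')^i\pmod p$. Given $d$, this leaves at most $k$ classes for $d'$ modulo each $p\mid Q$, and so $O(N^\eta)$ classes modulo $Q_0$. There are therefore $O(N^\eta D^2/\min\{Q_0,D\})$ special pairs. Summing \eqref{special} and comparing with \eqref{lower}, we obtain
\[
\frac{N^2D^2}{Z(\log N)^2}\ll ND+\frac{N^{2+\eta}D^2}{QV\min\{Q_0,D\}}.
\]
By \eqref{sizes}, the term $ND$ is of smaller order than the left side, and the lemma follows.
\end{proof}

\section{Proofs of Theorems \ref{general} and \ref{inhom}}

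\subsection{Choice of $\sigma$ and $\eta$}
Let $l$, $m$ and $s$ be as in Theorem \ref{general}, and fix $0<\sigma<1/s$. By \eqref{sdef}, there is an $\eta\in(0,\sigma/2)$ such that
\begin{equation}\label{etachoice}
\min\Big\{1-\frac{\sigma T_{k+1}}2,\ \frac{2m-1}{m+1}-\sigma T_{k+1}\Big\}>\sigma T_l+6\eta.
\end{equation}
In particular, \eqref{sigmacond} holds.

\subsection{Proof of Theorem \ref{general}}
It suffices to show that \eqref{avoid}, with $\gamma=0$, is impossible for large $N$. Suppose that it holds, and define $Q$, $Q_0$ and $V$ by \eqref{QV}. We will find a progression through $0$ on which the terms of $P$ of degree at least $m$ are negligible.

Let $\lambda$ be the least positive integer with $Q\mid\lambda^2$, and put
\[
U=\frac{N}{2k\lambda V^{1/2}}.
\]
We have both $\lambda^2\le QQ_0$ and $\lambda\le Q$. If $Q_0\le D$, then Lemma \ref{level} gives $\lambda^2V\ll ZN^{2\eta}$. If $Q_0>D$, it gives $\lambda V^{1/2}\le QV\ll ZN^{2\eta}/D$. In either case,
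\[
U\gg N^{-2\eta}\min\{NZ^{-1/2},\ NDZ^{-1}\}.
\]
It follows from \eqref{sizes} and \eqref{etachoice} that
\begin{equation}\label{Ubound}
U\ge N^{\sigma T_l+\eta}.
\end{equation}

Let $u$ be an integer with $1\le u\le U$, so that $1\le\lambda u\le N$. For $m\le i\le k$, the number $a_i(\lambda u)^i/q_i$ is an integer, and hence
\[
\|\alpha_i(\lambda u)^i\|\le|\beta_i|(\lambda U)^i\le\delta V(2kV^{1/2})^{-i}\le\frac\delta{2k}.
\]
Since $\alpha_i=0$ for $l<i<m$, we deduce from \eqref{avoid} that
\begin{equation}\label{lowdegree}
\Big\|\sum_{i=1}^l\alpha_i\lambda^iu^i\Big\|\ge\frac\delta2\qquad(1\le u\le U).
\end{equation}
This is absurd if $l=0$. If $l\ge1$, then Corollary \ref{translates} in degree $l$ and \eqref{Ubound} show that the minimum of the left side of \eqref{lowdegree} is $O(\delta N^{-\eta/(2T_l)})$. This contradicts \eqref{lowdegree} for large $N$, and Theorem \ref{general} is proved.

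\subsection{Proof of Theorem \ref{inhom}}
Note that
\[
\frac1{\rho_k}=\frac{k+1}{2k-1}\,T_{k+1}.
\]
The assertion about monomials is therefore the case $l=0$, $m=k$ of Theorem \ref{general}.

To prove \eqref{inhomeq}, take $m=k$, fix $0<\sigma<\rho_k$, and choose $\eta$ to satisfy \eqref{sigmacond}. Suppose that \eqref{avoid} holds for some $\gamma$ and some large $N$. By Lemma \ref{allmajor}, there is an integer $q_k$ with
\[
1\le q_k\le k!\,ND,\qquad\|q_k\alpha_k\|\ll DN^{1-k}.
\]
Since $D=o(N)$ and $q\ge N^2$, we have $q_k\le q/2$. But then
\[
\|q_k\alpha_k\|\ge\frac1q-\frac{q_k}{q^2}\ge\frac1{2q}\ge\frac{N^{2-k}}2,
\]
which is a contradiction. This proves \eqref{inhomeq}.

\appendix
\section{Rational approximations to $\alpha d^j$}

The following lemma was used in the proof of Lemma \ref{allmajor}. It is a spacing argument of the kind used for smooth Weyl sums (compare \cite{wooley}), applied to one small prime factor at a time.

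\begin{lemma}\label{descent}
Let $1\le j\le k$ and $\eta>0$, and let $N$ be large in terms of $k$ and $\eta$. Let $q\le N^{2k}$ be a positive integer, and suppose that
\[
N^{1/5}\le D\le N,\qquad1\le R\le N^2,\qquad0<\xi\le N^{-\eta}/R.
\]
Let $\alpha$ be a real number with $\|r\alpha\|>\xi(D/2)^{-j}$ for all integers $1\le r\le R$. Then there are at least $DN^{-\eta}$ integers $d\in(D/2,D]$, coprime to $q$, such that $\|r\alpha d^j\|>\xi$ for all integers $1\le r\le R$.
\end{lemma}

\begin{proof}
Call a real number $\theta$ \emph{$\zeta$-minor} if $\|r\theta\|>\zeta$ for all integers $1\le r\le R$. Fix an integer $\nu>2j/\eta$, and put $X=(D/2)^{1/\nu}$ and $Y=D^{1/\nu}$. Then $2R\xi Y^j<1$.

We claim that if $\zeta\le\xi$ and $\theta$ is $\zeta X^{-j}$-minor, then $\theta p^j$ is $\zeta$-minor for all but at most $1+2\log_2R$ primes $p\in(X,Y]$. Suppose that there are more exceptions. For each exceptional prime $p$, choose integers $1\le r_p\le R$ and $b_p$ with $|r_pp^j\theta-b_p|\le\zeta$. Any two exceptional primes satisfy
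\[
|b_pr_{p'}(p')^j-b_{p'}r_pp^j|\le2R\zeta Y^j<1.
\]
Hence all the fractions $b_p/(r_pp^j)$ are equal to a single reduced fraction $b/r$, and $r\mid r_pp^j$ for each exceptional $p$. Using two distinct primes, we see that $r\mid r_pr_{p'}$, so $r$ has at most $2\log_2R$ prime factors. Some exceptional prime $p$ therefore does not divide $r$. For this prime we have $r\mid r_p$, so $r\le R$ and $|r\theta-b|\le\zeta p^{-j}\le\zeta X^{-j}$. This contradiction proves the claim.

By hypothesis, $\alpha$ is $\xi X^{-j\nu}$-minor. We choose primes $p_1,\dots,p_\nu\in(X,Y]$ in turn, none dividing $q$, so that $\alpha(p_1\cdots p_i)^j$ is $\xi X^{-j(\nu-i)}$-minor for each $i$. By the claim, only $O(\log N)$ primes are excluded at each step, so the prime number theorem leaves $\gg Y/\log N$ choices. Each product $d=p_1\cdots p_\nu$ has the required properties and arises at most $\nu!$ times. We obtain $\gg D(\log N)^{-\nu}$ values of $d$, which is enough.
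\end{proof}

\begin{thebibliography}{99}

\bibitem{baker82} R.~C. Baker, Weyl sums and Diophantine approximation, \emph{J. London Math. Soc.} (2) 25 (1982), 25--34.

\bibitem{baker16} R.~C. Baker, Small fractional parts of polynomials, \emph{Funct. Approx. Comment. Math.} 55 (2016), 131--137.

\bibitem{bdg} J. Bourgain, C. Demeter, and L. Guth, Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three, \emph{Ann. of Math.} (2) 184 (2016), 633--682.

\bibitem{burgess} D.~A. Burgess, On character sums and primitive roots, \emph{Proc. London Math. Soc.} (3) 12 (1962), 179--192.

\bibitem{clpy} A. Carbery, Z.~K. Li, Y. Pang, and P.-L. Yung, A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve, arXiv:2510.04345.

\bibitem{danicic} I. Danicic, \emph{Contributions to number theory}, Ph.D. thesis, University of London, 1957.

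\bibitem{davenport} H. Davenport, On a theorem of Heilbronn, \emph{Quart. J. Math. Oxford} (2) 18 (1967), 339--344.

\bibitem{davidson} M. Davidson, Linear bounds and restricted moments in Waring's problem, arXiv:2611.38306.

\bibitem{ggw} S. Gan, S. Guo, and H. Wang, A restricted projection problem for fractal sets in $\R^n$, \emph{Camb. J. Math.} 12 (2024).

\bibitem{glyz} S. Guo, Z.~K. Li, P.-L. Yung, and P. Zorin-Kranich, A short proof of $\ell^2$ decoupling for the moment curve, \emph{Amer. J. Math.} 143 (2021), 1983--1998; arXiv:1912.09798.

\bibitem{giow} L. Guth, A. Iosevich, Y. Ou, and H. Wang, On Falconer's distance set problem in the plane, \emph{Invent. Math.} 219 (2020), 779--830.

\bibitem{heilbronn} H. Heilbronn, On the distribution of the sequence $n^2\theta \pmod 1$, \emph{Quart. J. Math. Oxford} 19 (1948), 249--256.

\bibitem{hu} X. Hu, Improved Weyl bounds on short intervals, arXiv:2609.02478.

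\bibitem{ps} M. Pramanik and A. Seeger, $L^p$ regularity of averages over curves and bounds for associated maximal operators, \emph{Amer. J. Math.} 129 (2007), 61--103.

\bibitem{vw} R.~C. Vaughan and T.~D. Wooley, Further improvements in Waring's problem, IV: higher powers, \emph{Acta Arith.} 94 (2000), 203--285.

\bibitem{vinogradov} I.~M. Vinogradov, \emph{The method of trigonometrical sums in the theory of numbers}, Interscience, London, 1954.

\bibitem{wooley} T.~D. Wooley, New estimates for smooth Weyl sums, \emph{J. London Math. Soc.} (2) 51 (1995), 1--13.

\end{thebibliography}
\end{document}
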